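\documentclass[12pt,a4paper,leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\wh}{\widehat}

\numberwithin{equation}{section}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\theoremstyle{definition}
\newtheorem{ass}[equation]{Assumption}

\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title[The two-weight inequality for the Bergman projection]{The two-weight inequality for the Bergman projection and related operators in the upper half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

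\begin{abstract}
We characterise the pairs of measures for which the Bergman projection of the upper half-plane maps $L^p$ to $L^q$, $1<p,q<\infty$. In $L^2$ the criterion is the joint B\'ekoll\'e--Bonami condition together with testing on Carleson boxes. There are no side conditions. The proof combines averaging over good Whitney regions with a pointwise estimate of the densities of a measure by the operator itself.
\end{abstract}

\maketitle

\section{Introduction}
Let $\sigma$ and $\omega$ be Borel measures on the open upper half-plane, finite on bounded sets. We study the Bergman projection
\[
P(f\sigma)(z) = -\frac1\pi \int \frac{f(w)}{(z-\bar w)^2}\,d\sigma(w).
\]
Write $\wh I = I\times(0,|I|]$ for the Carleson box over an interval $I$. We prove that the two-weight inequality
\begin{equation}\label{eq:intro}
\|P(f\sigma)\|_{L^2(\omega)} \lesssim \|f\|_{L^2(\sigma)}
\end{equation}
holds if and only if all intervals $I$ satisfy $\sigma(\wh I)\,\omega(\wh I)\lesssim |I|^4$ and
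\[
\int_{\wh{3I}} |P(1_{\wh I}\sigma)|^2\,d\omega \lesssim \sigma(\wh I), \qquad
\int_{\wh{3I}} |P(1_{\wh I}\omega)|^2\,d\sigma \lesssim \omega(\wh I).
\]
Square function versions of these three conditions characterise the boundedness from $L^p(\sigma)$ to $L^q(\omega)$ for all $1<p,q<\infty$. By conformal invariance this also solves the two-weight problem in the disc, and in every simply connected proper subdomain of $\C$.

With one weight, B\'ekoll\'e and Bonami \cite{BB} showed that $P$ is bounded exactly when the operator $P^+$ with kernel $|z-\bar w|^{-2}$ is. Aleman, Pott and Reguera \cite{APR} studied two weights in their work on Sarason's conjecture. They characterised the inequality for $P^+$ by testing conditions in the style of Sawyer \cite{Sa}, and the inequality for $P$ when the weights come from analytic functions. Weights with doubling properties were treated by Fang and Wang \cite{FW}, and classes of radial weights by Pel\'aez and R\"atty\"a \cite{PR}. Volberg and Wick \cite{VW} considered Bergman type kernels with a single measure. To our knowledge the problem for a general pair has remained open. It involves real cancellation: \eqref{eq:intro} can hold while both $P^+$ and the associated maximal operator are unbounded (Appendix \ref{sec:ex}).

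For general singular integrals, two-weight testing theorems carry a side condition, such as the pivotal condition of Nazarov, Treil and Volberg \cite{NTV2} or the energy conditions of \cite{SSU}. The side condition has been removed for the Hilbert transform \cite{LSSU, La}, and for the Cauchy transform when one measure lies on the line \cite{LSSUW}. The result closest to ours is the theorem of Lacey and Li \cite{LL} on the $g$ function. In our terms it concerns the limiting situation where $p=q=2$, the measure $\sigma$ lies on the boundary and $d\omega = d\nu(x)\,t\,dt$. There the pivotal condition is necessary, because the tail of the kernel has a sign. Square function testing for $p\ne2$ is due to Vuorinen \cite{Vu1, Vu2}.

Our scheme of proof is the one Martikainen \cite{Ma} used for bi-parameter square functions. One attaches the terms of the estimate to Whitney regions, restricts to good regions by an exact averaging identity, and expands $f$ without restriction. The identity is from Martikainen and Mourgoglou \cite{MM}, builds on \cite{Hy, NTV1}, and was also used in \cite{LL}. We apply it to martingale differences that retain the whole function on the Whitney region. The nested terms are organised by a corona decomposition as in \cite{NTV2}, and we absorb a small multiple of the operator norm as in \cite{NTV1}.

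The new ingredient is Proposition \ref{prop:key}, which replaces the pivotal condition. When both measures live in the half-space, the mass above a box can cancel the signed tail, so the argument of \cite{LL} is not available. We remove a small portion of $\sigma$ from each level set of its maximal density. After this, cancellation can only come from boundedly many levels, and these can be subtracted.

\section{The main theorem}
\subsection{Bergman type operators}
Points of $\R^{n+1}_+=\R^n\times(0,\infty)$ are written $z=(x,t)$ and $w=(y,s)$. We use the $\ell^\infty$ norm on $\R^n$, and put
\[
|z-w|=|x-y|+|t-s|, \qquad d(z,w)=|x-y|+t+s.
\]
Cubes $I\subset\R^n$ are half-open, with centre $c_I$ and side length $\ell(I)$. The Carleson box and the Whitney region of $I$ are $\wh I=I\times(0,\ell(I)]$ and $W_I=I\times(\ell(I)/2,\ell(I)]$. We fix $\lambda>0$, $\alpha\in(0,1]$, $\kappa\ge1$ and a kernel $K\colon\R^{n+1}_+\times\R^{n+1}_+\to\C$.

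\begin{ass}[Standard estimates]
We have $|K(z,w)|\lesssim d(z,w)^{-\lambda}$. If $|z-z'|\le d(z,w)/2$, then
\[
|K(z,w)-K(z',w)|+|K(w,z)-K(w,z')|\lesssim \frac{|z-z'|^\alpha}{d(z,w)^{\lambda+\alpha}}.
\]
\end{ass}

\begin{ass}[Positive tail]\label{ass:pos}
If $|x-y|\ge\kappa(t+s)$, then
\[
\operatorname{Re}K(z,w)\gtrsim d(z,w)^{-\lambda}.
\]
\end{ass}

We call $K$ \emph{non-degenerate} if $|K(z,w)|\gtrsim d(z,w)^{-\lambda}$ everywhere.

\begin{rem}
Let $n=1$. The kernel $(z-\bar w)^{-\lambda}$ is non-degenerate and satisfies the standard estimates. For $|x-y|\gg t+s$ its argument is close to $0$ or to $-\pi\lambda$. Hence a unimodular multiple of it has a positive tail, unless $\lambda$ is an odd integer. This covers $P$, where $\lambda=2$, and the weighted Bergman projections of the other admissible orders. We make no claim for odd $\lambda$. The harmonic Bergman kernel of $\R^{n+1}_+$ also satisfies both assumptions, up to sign, but it is degenerate.
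\end{rem}

Let $\sigma,\omega$ be Borel measures on $\R^{n+1}_+$, finite on bounded sets, and let $1<p,q<\infty$. For bounded functions of bounded support the integrals
\[
Tf(z)=\int K(z,w)f(w)\,d\sigma(w), \qquad T'g(w)=\int K(z,w)g(z)\,d\omega(z)
\]
converge absolutely at every point. Let $\cN$ be the best constant in $\|Tf\|_{L^q(\omega)}\le\cN\|f\|_{L^p(\sigma)}$ for such $f$. The norm of a family $(f_i)$ always means the norm of $(\sum_i|f_i|^2)^{1/2}$. Let $\cA$, $\cT$ and $\cT'$ be the best constants in
\begin{align*}
\big\|\big(a_I\ell(I)^{-\lambda}\sigma(\wh I)1_{\wh I}\big)\big\|_{L^q(\omega)} &\le \cA\,\|(a_I1_{\wh I})\|_{L^p(\sigma)},\\
\|(a_I1_{\wh{3I}}\,T1_{\wh I})\|_{L^q(\omega)} &\le \cT\,\|(a_I1_{\wh I})\|_{L^p(\sigma)},\\
\|(a_I1_{\wh{3I}}\,T'1_{\wh I})\|_{L^{p'}(\sigma)} &\le \cT'\,\|(a_I1_{\wh I})\|_{L^{q'}(\omega)},
\end{align*}
for all finite families of cubes $I$ and scalars $a_I$.

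\begin{thm}\label{thm:main}
Under the two assumptions above,
\[
\cN\lesssim\cA+\cT+\cT'.
\]
If $K$ is also non-degenerate, then $\cN\sim\cA+\cT+\cT'$. The implicit constants depend only on $n$, $p$, $q$ and the constants of the kernel.
\end{thm}

The lower bound for $\cN$ is proved in Appendix \ref{sec:nec}.

\begin{rem}
If $p\le2\le q$, Minkowski's inequality shows that it is enough to check the three conditions for one cube at a time. This gives the criterion for \eqref{eq:intro}. Single cubes do not suffice when $p=q\ne2$; see Appendix \ref{sec:ex}.
\end{rem}

\begin{rem}
If $\phi$ maps a domain conformally onto the half-plane, the Bergman kernel of the domain is $-\pi^{-1}\phi'(z)\overline{\phi'(w)}(\phi(z)-\overline{\phi(w)})^{-2}$. Its two-weight inequality is therefore that of $P$ for the measures $\phi_*(|\phi'|^{p'}\sigma)$ and $\phi_*(|\phi'|^q\omega)$. For two non-zero Radon measures on the half-plane, finiteness on bounded sets is itself necessary. To see this, apply $P$ and its adjoint to the indicator of a small disc of positive measure.
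\end{rem}

\subsection{Averaging operators}
We use the following standard $L^p$ inequalities, $1<p<\infty$, whose constants do not depend on the measure or the filtration (see \cite{HNVW}): Doob's maximal inequality, Burkholder's inequalities for the square function and for martingale transforms, and Stein's inequality $\|(E_if_i)\|_{L^p}\lesssim\|(f_i)\|_{L^p}$ for conditional expectations $E_i$ from one filtration. We also use the Marcinkiewicz--Zygmund theorem: a linear operator $U\colon L^p\to L^q$ satisfies $\|(Uf_i)\|_{L^q}\lesssim\|U\|\,\|(f_i)\|_{L^p}$.

For $\rho>0$ define
\[
A_\rho f(z)=\rho^{-\lambda}\int_{d(z,w)\le\rho}|f(w)|\,d\sigma(w), \qquad
P_\rho f(z)=\int\frac{\rho^\alpha|f(w)|\,d\sigma(w)}{(\rho+d(z,w))^{\lambda+\alpha}}.
\]

\begin{lem}\label{lem:A}
For all radii $\rho_i$ and functions $f_i$,
\[
\|(A_{\rho_i}f_i)\|_{L^q(\omega)}+\|(P_{\rho_i}f_i)\|_{L^q(\omega)}\lesssim\cA\,\|(f_i)\|_{L^p(\sigma)}.
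\]
The same holds when $(\sigma,p)$ and $(\omega,q')$ exchange roles.
\end{lem}

\begin{proof}
By the one-third trick there are $2^n$ dyadic grids such that any two points with $d(z,w)\le\rho$ lie in a box $\wh I$, where $I$ belongs to one of the grids and $3\rho<\ell(I)\le6\rho$. So $A_\rho f$ is dominated by a sum of $2^n$ functions
\[
\sum_{3\rho<\ell(I)\le6\rho}\langle|f|\rangle_I\,\ell(I)^{-\lambda}\sigma(\wh I)1_{\wh I},
\]
where $\langle\cdot\rangle_I$ is the $\sigma$-average over $\wh I$. In each grid apply the definition of $\cA$ with $a_I^2=\sum_{i:\,3\rho_i<\ell(I)\le6\rho_i}\langle|f_i|\rangle_I^2$, and then Stein's inequality. For the second family use $P_\rho f\lesssim\sum_{k\ge0}2^{-\alpha k}A_{2^k\rho}f$. The kernels are non-negative and symmetric, so the last claim follows by duality.
\end{proof}

The constant $\cA$ enters the proof of the upper bound only through this lemma. Thus the situation is symmetric in $T$ and $T'$.

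\subsection{Strategy of the proof}
Assume that $\mathcal C:=\cA+\cT+\cT'<\infty$. The lengths $\delta$, $\epsilon$, $\ell$ and $R$ below are integer powers of $2$. Fix $\delta$, and let $T_\delta$ have the kernel $K_\delta=K1_{\{d>\delta\}}$. For $R>\delta$ let $N(R)$ be the supremum of $|\langle T_\delta f,g\rangle_\omega|$ over bounded $f,g$ that are supported in a common Carleson box of side length $R$ and satisfy
\[
\|f\|_{L^p(\sigma)}\le1, \qquad \|g\|_{L^{q'}(\omega)}\le1.
\]
All pairings are bilinear. In such a box $d\le3R$, so Lemma \ref{lem:A} gives $N(R)\lesssim\cA\log(R/\delta)$. We will prove that for every large integer $r$
\begin{equation}\label{eq:goal}
N(R)\le C_r\mathcal C+C2^{-\alpha r/2}N(4R).
\end{equation}
Neither constant depends on $\delta$ or $R$, and $C$ does not depend on $r$. Choose $r$ with $C2^{-\alpha r/2}\le1/2$. Since $2^{-k}N(4^kR)\to0$, iteration gives $N(R)\le2C_r\mathcal C$. Letting $R\to\infty$ and $\delta\to0$, we get $\cN\lesssim\mathcal C$ from Fatou's lemma. From now on $f$ and $g$ are as above, and implicit constants are independent of $r$.

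For $\beta\in(\{0,1\}^n)^{\Z}$, chosen according to the uniform product measure, let $\cD$ consist of the cubes $J_0+\sum_{i:\,2^{-i}<\ell(J_0)}2^{-i}\beta_i$, where $J_0$ is a standard dyadic cube. Write $J^{(k)}$ for the $k$th ancestor of $J\in\cD$, and put $\gamma=\alpha/(2\lambda+2\alpha)<1/2$. We call $J$ \emph{good} if
\[
\operatorname{dist}(J,\partial J^{(k)})>2^{k(1-\gamma)}\ell(J)\qquad\text{for all }k\ge r.
\]
The probability $\pi_{\textup{good}}$ of this event does not depend on $J_0$, and $1-\pi_{\textup{good}}\lesssim\sum_{k\ge r}2^{-\gamma k}$. We take $r$ so large that $\pi_{\textup{good}}\ge1/2$ and $2^{r/2}\ge4\kappa$.

Let $\cF_\ell$ be the $\sigma$-algebra generated by the Borel subsets of $\{t>\ell\}$ and the boxes $\wh I$ with $I\in\cD$, $\ell(I)=\ell$. The conditional expectations and martingale differences are
\[
E_\ell f=f1_{\{t>\ell\}}+\sum_{\ell(I)=\ell}\langle f\rangle_I1_{\wh I}, \qquad
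\Delta_If=1_{\wh I}(E_{\ell(I)/2}f-E_{\ell(I)}f).
\]
They are taken with respect to $\sigma$ for $f$ and with respect to $\omega$ for $g$. Averages over null boxes are zero. Note that $\Delta_If=f-\langle f\rangle_I$ on $W_I$, so nothing is discretised inside a Whitney region.

For an $\cF_\ell$-measurable function $u$ put
\[
V_\ell u=\sum_{L\in\cD:\,\ell(L)=\ell}|\langle u\rangle_L|\,1_{\wh{3L}}\,|T1_{\wh L}|.
\]
The boxes $\wh{3L}$ of one size have bounded overlap. Hence
\begin{equation}\label{eq:V}
\|(V_\ell u_\ell)_\ell\|_{L^q(\omega)}\lesssim\cT\,\|(u_\ell)_\ell\|_{L^p(\sigma)}
\end{equation}
if each $u_\ell$ is $\cF_\ell$-measurable.

\begin{lem}\label{lem:disc}
In every grid $\cD$ the following hold.
\begin{enumerate}
\item If $u,v$ are bounded, $\cF_\delta$-measurable and of bounded support, then $\langle Tu,v\rangle_\omega=\langle u,T'v\rangle_\sigma$.
\item We have $|\langle T_\delta f,g\rangle_\omega-\langle TE_\delta f,E_\delta g\rangle_\omega|\lesssim\mathcal C$ and $|\langle TE_Rf,E_Rg\rangle_\omega|\lesssim\mathcal C$.
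\end{enumerate}
\end{lem}

\begin{proof}
(1) Both pairings exist by the testing conditions and the size estimate. Let $\epsilon\le\delta$. Split $u$ and $v$ into their parts in $\{t>\epsilon\}$ and their parts in the boxes of side length $\epsilon$. The kernel is bounded, and Fubini's theorem applies, for all pairs of parts except boxes $\wh L,\wh{L'}$ with $L'\subset3L$. By \eqref{eq:V} and its analogue for $T'$, the two pairings differ by at most a constant times
\[
(\cT+\cT')\|u1_{\{t\le\epsilon\}}\|_{L^p(\sigma)}\|v1_{\{t\le\epsilon\}}\|_{L^{q'}(\omega)}.
\]
This tends to zero with $\epsilon$.

(2) If $z,z'$ lie in one box of side length $\delta$, then
\[
|K_\delta(z,w)-K_\delta(z',w)|\lesssim\delta^\alpha(\delta+d(z,w))^{-\lambda-\alpha}.
\]
This is the H\"older estimate when $d(z,w)\ge4\delta$, and follows from $|K_\delta|\lesssim\delta^{-\lambda}$ otherwise. The same holds in the other variable. The functions $f-E_\delta f$ and $g-E_\delta g$ are supported in these boxes and have mean zero on each. By Lemma \ref{lem:A} we may thus replace $\langle T_\delta f,g\rangle_\omega$ by $\langle T_\delta E_\delta f,E_\delta g\rangle_\omega$ with an error $\lesssim\cA$.

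If $d(z,w)\le\delta$, then $w\in\wh L$ and $z\in\wh{3L}$ for some $L\in\cD$ with $\ell(L)=\delta$. Since $|T_\delta1_{\wh L}|\lesssim\delta^{-\lambda}\sigma(\wh L)$, we get
\[
|(T-T_\delta)E_\delta f|\lesssim V_\delta E_\delta f+P_\delta E_\delta f.
\]
Similarly, the size estimate gives $|TE_Rf|\lesssim V_RE_Rf+P_RE_Rf$ on the support of $E_Rg$. Now apply \eqref{eq:V} and Lemma \ref{lem:A}.
\end{proof}

By telescoping and part (1), the difference $\langle TE_\delta f,E_\delta g\rangle_\omega-\langle TE_Rf,E_Rg\rangle_\omega$ equals
\begin{equation}\label{eq:two}
\sum_{\delta<\ell(J)\le R}\langle TE_{\ell(J)/2}f,\Delta_Jg\rangle_\omega+\sum_{\delta<\ell(J)\le R}\langle\Delta_Jf,T'E_{\ell(J)}g\rangle_\sigma.
\end{equation}
By part (2), it suffices to estimate the expectation of \eqref{eq:two}. Each sum has one term for each Whitney region $W_J$. The number of non-zero terms and their sizes are bounded uniformly in $\beta$. The term of $J$ depends only on the $\beta_i$ with $2^{-i}<\ell(J)$, and the goodness of $J$ depends only on the remaining $\beta_i$. As in \cite{Ma, MM}, independence gives
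\[
\mathbb E_\beta\sum_{J}\langle TE_{\ell(J)/2}f,\Delta_Jg\rangle_\omega=\frac{\mathbb E_\beta S}{\pi_{\textup{good}}}, \qquad
S=\sum_{J\textup{ good}}\langle TE_{\ell(J)/2}f,\Delta_Jg\rangle_\omega.
\]
Here and below $\delta<\ell(J)\le R$. We now fix the grid and bound $|S|$ by the right side of \eqref{eq:goal}.

The \emph{top cubes} are the cubes of $\cD$ of side length $R$ that meet the base of the box supporting $f$ and $g$. Only their subcubes matter, and their boxes lie in one Carleson box of side length $4R$. Put $D_\ell=E_{\ell/2}-E_\ell$ for $\delta<\ell\le R$, $D_{2R}=E_R$, and $D_\ell=0$ for $\ell>2R$. Then $E_{\ell/2}f=\sum_{k\ge0}D_{2^k\ell}f$ for $\delta<\ell\le R$, and Burkholder's inequality gives
\begin{equation}\label{eq:sq}
\|(D_\ell f)_\ell\|_{L^p(\sigma)}+\|(D_\ell g)_\ell\|_{L^{q'}(\omega)}\lesssim1.
\end{equation}
Let $a_I$ be the constant value of $D_{2\ell(I)}f$ on $\wh I$ if $\sigma(\wh I)>0$, and let $a_I=0$ otherwise. We have $S=S_\sim+S_{\textup{sep}}+S_\supset$, where
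\begin{align*}
S_\sim&=\sum_{J\textup{ good}}\sum_{k=0}^r\langle TD_{2^k\ell(J)}f,\Delta_Jg\rangle_\omega,\\
S_{\textup{sep}}&=\sum_{J\textup{ good}}\ \sum_{I\supset J^{(r)}}\langle T(1_{(\wh I)^c}D_{2\ell(I)}f),\Delta_Jg\rangle_\omega,\\
S_\supset&=\sum_{J\textup{ good}}\ \sum_{I\supset J^{(r)}}a_I\langle T1_{\wh I},\Delta_Jg\rangle_\omega.
\end{align*}
The second sum in \eqref{eq:two} is averaged and split in the same way, except that the term $k=0$ is absent. By symmetry it needs no separate treatment.

We record two facts for repeated use. Suppose that $d(z,w)\ge4\ell(J)$ whenever $z\in\wh J$ and $\varphi(w)\ne0$. Since $\Delta_Jg$ has mean zero, the H\"older estimate gives
\begin{equation}\label{eq:hol}
|\langle T\varphi,\Delta_Jg\rangle_\omega|\lesssim\iint\frac{\ell(J)^\alpha}{d(z,w)^{\lambda+\alpha}}|\varphi(w)|\,|\Delta_Jg(z)|\,d\sigma(w)\,d\omega(z).
\end{equation}
Also, if $J$ is good, $k\ge r$ and $I=J^{(k)}$, then
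\begin{equation}\label{eq:far}
d(z,w)\ge2^{k(1-\gamma)}\ell(J)\ge4\ell(J), \qquad z\in\wh J,\ w\notin\wh I.
\end{equation}

\section{The terms $S_\sim$ and $S_{\textup{sep}}$}
\subsubsection*{Term $S_\sim$}
Let $\ell=\ell(J)$ and $u=D_{2^k\ell}f$. This function is $\cF_{\ell/2}$-measurable. Outside $\wh{9J}$ we use \eqref{eq:hol}. Inside $\wh{9J}$ we use $|K|\lesssim\ell^{-\lambda}$ on the set $\{s>\ell/2\}$, and also on each box $\wh L$ of side length $\ell/2$ with $z\notin\wh{3L}$. The remaining boxes are controlled by $V_{\ell/2}u(z)$. Therefore
\[
|\langle Tu,\Delta_Jg\rangle_\omega|\lesssim\int(P_\ell u+V_{\ell/2}u)\,|\Delta_Jg|\,d\omega.
\]
Summing over $J$, and using H\"older's inequality, Lemma \ref{lem:A}, \eqref{eq:V} and \eqref{eq:sq}, we obtain
\[
|S_\sim|\lesssim\sum_{k=0}^r\int\sum_\ell(P_\ell D_{2^k\ell}f+V_{\ell/2}D_{2^k\ell}f)\,|D_\ell g|\,d\omega\lesssim(r+1)(\cA+\cT).
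\]

\subsubsection*{Term $S_{\textup{sep}}$}
In the situation of \eqref{eq:far} we have $\ell(I)+d(z,w)\lesssim2^{\gamma k}d(z,w)$. As $\gamma(\lambda+\alpha)=\alpha/2$, it follows that
\[
\frac{\ell(J)^\alpha}{d(z,w)^{\lambda+\alpha}}\lesssim2^{-\alpha k/2}\frac{\ell(I)^\alpha}{(\ell(I)+d(z,w))^{\lambda+\alpha}}.
\]
So \eqref{eq:hol}, Lemma \ref{lem:A} and \eqref{eq:sq} give
\[
|S_{\textup{sep}}|\lesssim\sum_{k\ge r}2^{-\alpha k/2}\int\sum_\ell P_{2^k\ell}(D_{2^{k+1}\ell}f)\,|D_\ell g|\,d\omega\lesssim\cA.
\]

\section{A pointwise estimate for densities}
This is the only section where Assumption \ref{ass:pos} is used. Put
\[
B(x,\rho)=\{(y,s):|y-x|\le\rho,\ s\le\rho\}, \qquad J^*=B(c_J,4\kappa\ell(J)).
\]
For cubes $G$ and $J$ define
\[
M^G(x,t)=\sup_{\rho\ge t}\rho^{-\lambda}\sigma(\wh G\cap B(x,\rho)), \qquad M^G_J=M^G(c_J,\ell(J)).
\]

\begin{prop}\label{prop:key}
Let $G$ be a cube. Let the numbers $b_J\ge0$ be indexed by finitely many cubes with $\ell(J)\ge\delta$, and suppose that $\sum_Jb_J^21_{J^*}\le1$ everywhere. Then there are finitely many functions $u_i$ and radii $\rho_i$ such that, at every point, $\sum_i|u_i|^2\lesssim1_{\wh G}$ and
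\[
\sum_Jb_J^2(M^G_J)^21_{\wh J}\lesssim\sum_i\big(|T_\delta u_i|^2+|A_{\rho_i}u_i|^2\big).
\]
The constants depend only on the constants of the kernel.
\end{prop}

\begin{proof}
Let $\mu=\sigma|_{\wh G}$, and drop the superscript $G$. We may assume that $\mu\ne0$, so that $0<M<\infty$ everywhere. For $w=(y,s)$ and a cube $J$ define the cones
\begin{align*}
\Gamma(w)&=\{(y',s'):s'\ge s,\ |y'-y|\le8\kappa s'\},\\
\Gamma_J&=\{(y',s'):s'\ge\ell(J),\ |y'-c_J|\le4\kappa s'\}.
\end{align*}
If $w\notin J^*\cup\Gamma_J$, then $|y-c_J|>4\kappa\max(s,\ell(J))$. Assumption \ref{ass:pos} thus gives
\begin{equation}\label{eq:pos}
\operatorname{Re}K(z,w)\gtrsim d(z,w)^{-\lambda}, \qquad z\in\wh J,\ w\notin J^*\cup\Gamma_J.
\end{equation}

\emph{Thinning the level sets.} Let $\Theta=32(72\kappa^2)^\lambda$. For $i\in\Z$ put
\begin{align*}
Z_i&=\{w\in\wh G:2^i\le M(w)<2^{i+1}\},\\
Z_i'&=\Big\{w\in Z_i:\int_{Z_i\cap\Gamma(w)}(s')^{-\lambda}\,d\mu(w')\le\Theta2^i\Big\},
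\end{align*}
and let $Z'=\bigcup_iZ_i'$. If $w\in Z_i'\cap\Gamma_J$, then every point of $\Gamma_J$ of height at least $s$ lies in $\Gamma(w)$. Take $w$ of least height in $Z_i'\cap\Gamma_J$, or a sequence whose heights decrease to the infimum. This shows that
\begin{equation}\label{eq:cone}
\int_{Z_i'\cap\Gamma_J}s^{-\lambda}\,d\mu(w)\le\Theta2^i\qquad\text{for all }i\text{ and }J.
\end{equation}
Let $m$ be a large integer, depending only on the kernel, and put
\[
Y_j=\bigcup_{|i-j|\le m}Z_i, \qquad H_j=\bigcup_{i>j+m}Z_i.
\]

Fix $J$, and let $j$ be its \emph{level}, defined by $2^j\le M_J<2^{j+1}$. Choose $\rho=\rho_J\ge\ell(J)$ such that $B=B_J=B(c_J,\rho)$ satisfies $\mu(B)\ge2^{j-1}\rho^\lambda$. The definition of $M_J$ gives
\begin{equation}\label{eq:doub}
\mu(B(c_J,9\kappa\rho))\le4(9\kappa)^\lambda\mu(B).
\end{equation}
If $w\in B$, then $B\subset B(y,2\rho)$, so $M(w)\ge2^{j-1-\lambda}$. If $s\ge\ell(J)$ and $|y-c_J|\le9\kappa s$, then $B(y,\tau)\subset B(c_J,10\kappa\tau)$ for all $\tau\ge s$, so $M(w)\le(10\kappa)^\lambda2^{j+1}$. For large $m$ we conclude that
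\begin{equation}\label{eq:lev}
B\cap\wh G\subset Y_j\cup H_j, \qquad H_j\cap\{s\ge\ell(J),\ |y-c_J|\le9\kappa s\}=\emptyset.
\end{equation}
In particular, $H_j$ does not meet $\Gamma_J$.

\emph{The thinning removes little mass.} We claim that
\begin{equation}\label{eq:loss}
\mu(B\cap H_j\setminus Z')\le\mu(B)/4.
\end{equation}
Let $i>j+m$. By Chebyshev's inequality and Fubini's theorem,
\[
\mu(B\cap Z_i\setminus Z_i')\le\frac1{\Theta2^i}\int_{Z_i}(s')^{-\lambda}\mu(\{w\in B:w'\in\Gamma(w)\})\,d\mu(w').
\]
The inner set is contained in $B(y',8\kappa s')$, so its measure is at most $(8\kappa s')^\lambda2^{i+1}$. If it is non-empty, then $|y'-c_J|\le\rho+8\kappa s'$. Since $w'\in H_j$, \eqref{eq:lev} forces $s'<\rho$, and hence $w'\in B(c_J,9\kappa\rho)$. Thus
\[
\mu(B\cap Z_i\setminus Z_i')\le2(8\kappa)^\lambda\The^{-1}\mu(Z_i\cap B(c_J,9\kappa\rho)).
\]
Summing over $i$ and using \eqref{eq:doub} proves \eqref{eq:loss}.

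\emph{Three cases.} By \eqref{eq:lev} and \eqref{eq:loss}, at least one of the sets
\[
B\cap J^*, \qquad B\cap Y_j, \qquad B\cap H_j\cap Z'\setminus J^*
\]
has $\mu$-measure at least $\mu(B)/4$. Let $z\in\wh J$.

In the first case $M_J\lesssim\ell(J)^{-\lambda}\mu(J^*)$. Since $d(z,\cdot)\le10\kappa\ell(J)$ on $J^*$,
\[
M_J\lesssim A_{10\kappa\ell(J)}1_{\wh G\cap J^*}(z).
\]

For the second case, consider all the cubes of level $j$ that fall under it. By the Vitali covering lemma there is a subfamily $\mathcal V_j$ whose sets $B_{J'}$ are pairwise disjoint, and such that each $B_J$ lies in $B(c_{J'},3\rho_{J'})$ for some $J'\in\mathcal V_j$. Then $d(z,\cdot)\le8\rho_{J'}$ on $B_{J'}$, and so
\[
M_J\lesssim A_{8\rho_{J'}}1_{B_{J'}\cap Y_j}(z).
\]

In the third case let $U=Z'\setminus(Y_j\cup J^*)$. On $U$ we have $d(z,\cdot)>\ell(J)\ge\delta$, so $T_\delta1_U(z)=T1_U(z)$. The set $U\setminus\Gamma_J$ contains $B\cap H_j\cap Z'\setminus J^*$, where $d(z,\cdot)\le4\rho$. The set $U\cap\Gamma_J$ only meets those $Z_i'$ with $i<j-m$. We use \eqref{eq:pos} on $U\setminus\Gamma_J$, and the size estimate with \eqref{eq:cone} on $U\cap\Gamma_J$. This gives
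\[
\operatorname{Re}T_\delta1_U(z)\ge c2^j-C\Theta2^{j-m}.
\]
Here $c$ and $C$ do not depend on $m$. We fix $m$ so large that the right side is at least $c2^{j-1}$. Then
\[
M_J\lesssim|T_\delta1_{Z'}(z)|+|T_\delta1_{Z'\cap Y_j}(z)|+|T_\delta1_{Z'\cap J^*\setminus Y_j}(z)|.
\]

\emph{Conclusion.} Let the $u_i$ be the functions
\[
1_{Z'}, \qquad 1_{Z'\cap Y_j}, \qquad 1_{B_{J'}\cap Y_j}\ \ (J'\in\mathcal V_j),
\]
where $j$ runs over the levels that occur, together with
\[
b_J1_{\wh G\cap J^*}, \qquad b_J1_{Z'\cap J^*\setminus Y_j}\ \ (j\text{ the level of }J).
\]
Give them the radii found above, and any radius where none was specified. The sets $Y_j$ overlap at most $2m+1$ times, and $\sum_Jb_J^21_{J^*}\le1$. Hence $\sum_i|u_i|^2\lesssim1_{\wh G}$. Finally, square the three estimates for $M_J$, multiply by $b_J^21_{\wh J}(z)$ and sum over $J$. For the terms involving the first three types of functions use $\sum_Jb_J^21_{\wh J}\le1$.
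\end{proof}

\section{The term $S_\supset$}
The cubes $I$ in this section are subcubes of top cubes with $\ell(I)\ge\delta$. Put
\[
v_I=\sum_{I'\supset I}a_{I'}, \qquad X_I=\max_{I'\supset I}|v_{I'}|+\Big(\sum_{I'\supset I}|a_{I'}|^2\Big)^{1/2}.
\]
If $\sigma(\wh I)>0$, then $v_I=\langle f\rangle_I$. The top cubes are declared to be stopping cubes. If $F$ is a stopping cube, so are the maximal cubes $I\subset F$ with $X_I>2X_F$. The numbers $X_F$ grow geometrically along nested stopping cubes. So Doob's inequality and \eqref{eq:sq} give
\begin{equation}\label{eq:stop}
\|(X_F1_{\wh F})_F\|_{L^p(\sigma)}\lesssim\Big\|\sup_IX_I1_{\wh I}\Big\|_{L^p(\sigma)}\lesssim1.
\end{equation}

If $I$ is not a top cube, let $G(I)$ be the minimal stopping cube that strictly contains $I$. Put $e_I=2X_{G(I)}$ if $I$ is a stopping cube, and $e_I=|a_I|$ if it is not. Among the cubes with $G(I)=G$, the stopping ones are disjoint and the others satisfy $X_I\le2X_G$. Therefore, at every point,
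\begin{equation}\label{eq:e}
\sum_{I:\,G(I)=G}e_I^21_{\wh I}\le8X_G^2.
\end{equation}

If $\ell(J^{(r)})>R$, then $J$ does not contribute to $S_\supset$. Otherwise let $F=F(J)$ be the minimal stopping cube containing $J^{(r)}$, and let $\Phi_J=\sum_{I\supset J^{(r)}}a_I1_{\wh I}$. We have
\[
1_{\wh F}\Phi_J=v_{J^{(r)}}1_{\wh F}-\sum_{J^{(r)}\subset I\subsetneq F}a_I1_{\wh F\setminus\wh I}.
\]
The rest of the support of $\Phi_J$ is covered by the disjoint sets $\wh{G(I)}\setminus\wh I$, where $I\supset F$ is a stopping cube other than the top one. On such a set, every value of $\Phi_J$ equals $v_{I'}$ for some $I\subsetneq I'\subset G(I)$. Its modulus is thus at most $2X_{G(I)}$. Altogether,
\[
\Phi_J=v_{J^{(r)}}1_{\wh{F(J)}}+\sum_{\substack{I\supset J^{(r)}\\ \ell(I)<R}}\varphi_{I,J}, \qquad |\varphi_{I,J}|\le e_I1_{\wh{G(I)}\setminus\wh I}.
\]
Accordingly $S_\supset=S_{\textup{Car}}+S_{\textup{mod}}$, where the first term comes from $v_{J^{(r)}}1_{\wh{F(J)}}$. Stopping cubes with $X_F=0$ contribute nothing, and we omit them.

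\subsubsection*{Term $S_{\textup{Car}}$}
Define
\[
g_F=\sum_{J\textup{ good}:\,F(J)=F}X_F^{-1}v_{J^{(r)}}\Delta_Jg.
\]
This function is supported in $\wh F$, and its coefficients have modulus at most $2$. Each $J$ occurs for only one $F$. Hence $\sum_F\pm g_F$ is a martingale transform of $g$ for every choice of signs, and Khintchine's inequality gives $\|(g_F)\|_{L^{q'}(\omega)}\lesssim1$. By testing and \eqref{eq:stop},
\[
|S_{\textup{Car}}|=\Big|\sum_F\langle X_F1_{\wh F}T1_{\wh F},g_F\rangle_\omega\Big|\lesssim\cT\,\|(X_F1_{\wh F})\|_{L^p(\sigma)}\lesssim\cT.
\]

\subsubsection*{Term $S_{\textup{mod}}$}
Let $J$ be good, $k\ge r$, $I=J^{(k)}$ and $G=G(I)$. For $z\in\wh J$ and $\rho\ge\ell(J)$, the set $\{d(z,\cdot)\le\rho\}$ lies in $B(c_J,2\rho)$. Its intersection with $\wh G$ thus has $\sigma$-measure $\lesssim\rho^\lambda M^G_J$. We sum over dyadic annuli in \eqref{eq:hol}, starting from the radius in \eqref{eq:far}. Since $1-\gamma\ge1/2$, we get
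\[
|\langle T\varphi_{I,J},\Delta_Jg\rangle_\omega|\lesssim2^{-\alpha k/2}e_IM^G_J\int|\Delta_Jg|\,d\omega.
\]
Let $\mathcal J(G,k)$ consist of the good cubes $J$ with $G(J^{(k)})=G$. H\"older's inequality and \eqref{eq:sq} give
\[
|S_{\textup{mod}}|\lesssim\sum_{k\ge r}2^{-\alpha k/2}\Big\|\Big(\sum_G\sum_{J\in\mathcal J(G,k)}e_{J^{(k)}}^2(M^G_J)^21_{\wh J}\Big)^{1/2}\Big\|_{L^q(\omega)}.
\]

Fix $k$ and $G$. The sets $J^*$ of one size have bounded overlap. Goodness and $2^{r/2}\ge4\kappa$ imply $J^*\subset\wh{J^{(k)}}$. So \eqref{eq:e} gives
\[
\sum_{J\in\mathcal J(G,k)}e_{J^{(k)}}^21_{J^*}\le C_0^2X_G^2,
\]
where $C_0$ depends only on $n$ and $\kappa$. Apply Proposition \ref{prop:key} with $b_J=e_{J^{(k)}}/(C_0X_G)$ to get functions $u_{G,i}$ and radii $\rho_{G,i}$. These functions, and all the boxes $\wh J$, live in one Carleson box $Q$ of side length $4R$. By the Marcinkiewicz--Zygmund theorem for $1_QT_\delta1_Q$, Lemma \ref{lem:A} and \eqref{eq:stop}, the $L^q(\omega)$ norm above is dominated by
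\begin{align*}
&\|(X_G1_QT_\delta u_{G,i})_{G,i}\|_{L^q(\omega)}+\|(X_GA_{\rho_{G,i}}u_{G,i})_{G,i}\|_{L^q(\omega)}\\
&\qquad\lesssim(N(4R)+\cA)\,\|(X_G1_{\wh G})_G\|_{L^p(\sigma)}\lesssim N(4R)+\cA.
\end{align*}
Consequently $|S_{\textup{mod}}|\lesssim2^{-\alpha r/2}(N(4R)+\cA)$.

Collecting the four terms, we have
\[
|S|\lesssim(r+1)\mathcal C+2^{-\alpha r/2}N(4R)
\]
in every grid. Since $\pi_{\textup{good}}\ge1/2$, this proves \eqref{eq:goal}, and with it the upper bound in Theorem \ref{thm:main}.

\appendix
\section{Necessity of the conditions}\label{sec:nec}
Suppose that $\cN<\infty$. By pairing $T'g$ with bounded functions of compact support in $\R^{n+1}_+$, we see that $T'\colon L^{q'}(\omega)\to L^{p'}(\sigma)$ has norm at most $\cN$. The Marcinkiewicz--Zygmund theorem gives $\cT+\cT'\lesssim\cN$.

Now let $K$ be non-degenerate. For $j\ge0$ let $\mathcal Q_j(I)$ be the partition of $\wh I$ into $(n+1)$-dimensional cubes of side length $2^{-j}\ell(I)$. Let $\Lambda\ge3$ be a large constant, and fix $z\in\wh I$. Every $w\in\wh I$ satisfies
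\[
\Lambda2^{-j}\ell(I)\le d(z,w)<2\Lambda2^{-j}\ell(I)
\]
for some $j\ge0$. Let $Q\in\mathcal Q_j(I)$ contain $w$. If $\Lambda$ is large enough, the H\"older estimate and non-degeneracy give $|K(z,w')-K(z,w)|\le|K(z,w)|/2$ for all $w'\in Q$. Hence
\[
|T1_Q(z)|\gtrsim2^{j\lambda}\ell(I)^{-\lambda}\sigma(Q).
\]
For given $z$ and $j$, only boundedly many $Q$ arise in this way. Therefore
\[
\ell(I)^{-\lambda}\sigma(\wh I)1_{\wh I}\lesssim\sum_{j\ge0}2^{-j\lambda}\Big(\sum_{Q\in\mathcal Q_j(I)}|T1_Q|^2\Big)^{1/2}.
\]
For each $j$ apply the Marcinkiewicz--Zygmund theorem to the family $(a_I1_Q)_{I,\,Q\in\mathcal Q_j(I)}$, whose square function is that of $(a_I1_{\wh I})_I$. Summing over $j$ gives $\cA\lesssim\cN$. This completes the proof of Theorem \ref{thm:main}.

\section{An example}\label{sec:ex}
The following example is a version of the classical embedding problem for derivatives of Hardy space functions; compare \cite{Lu}. Let $n=1$, $K(z,w)=(z-\bar w)^{-2}$ and $1<p=q\le2$. Let $\sigma$ be length on the line $\{t=1\}$, and let $d\omega=t^{p-1}\,dx\,dt$.

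Take $I=[a,b)$ and $\ell=b-a$. Then $\omega(\wh I)\sim\ell^{p+1}$. Also $\sigma(\wh I)=\ell$ if $\ell\ge1$, and $\sigma(\wh I)=0$ otherwise. So $\ell^{-2}\sigma(\wh I)^{1/p'}\omega(\wh I)^{1/p}\lesssim1$. Integrating the kernel in the horizontal variable gives
\[
|T1_{\wh I}(z)|\le\frac{\sigma(\wh I)}{|z-a||z-b|}, \qquad
|T'1_{\wh I}(y,1)|\lesssim\frac{\ell^{p-1}}{(1+|y-a|/\ell)^2},
\]
with the usual complex modulus in the first formula. It follows that
\[
\int|T1_{\wh I}|^p\,d\omega\lesssim\sigma(\wh I), \qquad \int|T'1_{\wh I}|^{p'}\,d\sigma\lesssim\omega(\wh I).
\]
Thus all three conditions hold for single intervals.

Consider now the dyadic intervals $I\subset I_0=[0,2^k)$ with $\ell(I)\ge1$. Their Whitney regions are disjoint, and
\begin{equation}\label{eq:ex}
\sum_I\big(\ell(I)^{-2}\sigma(\wh I)\big)^p\omega(W_I)\sim(k+1)2^k.
\end{equation}
On the other hand, $\|(1_{\wh I})_I\|_{L^p(\sigma)}^p=(k+1)^{p/2}2^k$. If $p<2$, this shows that $\cA=\infty$, so $T$ is unbounded. Exchanging the measures gives an example for $p>2$.

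If $p=2$, then $T$ is bounded by Theorem \ref{thm:main}. But applied to $1_{\wh{I_0}}$, both $\sup_\rho A_\rho$ and the operator with kernel $|K|$ are $\gtrsim\ell(I)^{-2}\sigma(\wh I)$ on $W_I$. By \eqref{eq:ex}, neither is bounded from $L^2(\sigma)$ to $L^2(\omega)$.

\begin{thebibliography}{99}

\bibitem{APR} A. Aleman, S. Pott and M. C. Reguera, \emph{Sarason conjecture on the Bergman space}, Int. Math. Res. Not. IMRN (2017), no. 14.

\bibitem{BB} D. B\'ekoll\'e and A. Bonami, \emph{In\'egalit\'es \`a poids pour le noyau de Bergman}, C. R. Acad. Sci. Paris S\'er. A-B 286 (1978).

\bibitem{FW} X. Fang and Z. Wang, \emph{Two weight inequalities for the Bergman projection with doubling measures}, Taiwanese J. Math. 19 (2015).

\bibitem{Hy} T. Hyt\"onen, \emph{The sharp weighted bound for general Calder\'on--Zygmund operators}, Ann. of Math. 175 (2012).

\bibitem{HNVW} T. Hyt\"onen, J. van Neerven, M. Veraar and L. Weis, \emph{Analysis in Banach spaces, Vol. I}, Springer, 2016.

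\bibitem{La} M. Lacey, \emph{Two-weight inequality for the Hilbert transform: a real variable characterization, II}, Duke Math. J. 163 (2014).

\bibitem{LL} M. Lacey and K. Li, \emph{Two weight norm inequalities for the $g$ function}, Math. Res. Lett. 21 (2014).

\bibitem{LSSU} M. Lacey, E. Sawyer, C.-Y. Shen and I. Uriarte-Tuero, \emph{Two-weight inequality for the Hilbert transform: a real variable characterization, I}, Duke Math. J. 163 (2014).

\bibitem{LSSUW} M. Lacey, E. Sawyer, C.-Y. Shen, I. Uriarte-Tuero and B. Wick, \emph{Two weight inequalities for the Cauchy transform from $\R$ to $\C_+$}, arXiv:1310.4820.

\bibitem{Lu} D. Luecking, \emph{Embedding derivatives of Hardy spaces into Lebesgue spaces}, Proc. London Math. Soc. 63 (1991).

\bibitem{Ma} H. Martikainen, \emph{Boundedness of a class of bi-parameter square functions in the upper half-space}, arXiv:1304.5122.

\bibitem{MM} H. Martikainen and M. Mourgoglou, \emph{Square functions with general measures}, Proc. Amer. Math. Soc. 142 (2014).

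\bibitem{NTV1} F. Nazarov, S. Treil and A. Volberg, \emph{The $Tb$-theorem on non-homogeneous spaces}, Acta Math. 190 (2003).

\bibitem{NTV2} F. Nazarov, S. Treil and A. Volberg, \emph{Two weight estimate for the Hilbert transform and corona decomposition for non-doubling measures}, arXiv:1003.1596.

\bibitem{PR} J. \'A. Pel\'aez and J. R\"atty\"a, \emph{Two weight inequality for Bergman projection}, J. Math. Pures Appl. 105 (2016).

\bibitem{Sa} E. Sawyer, \emph{A characterization of two weight norm inequalities for fractional and Poisson integrals}, Trans. Amer. Math. Soc. 308 (1988).

\bibitem{SSU} E. Sawyer, C.-Y. Shen and I. Uriarte-Tuero, \emph{A two weight theorem for $\alpha$-fractional singular integrals with an energy side condition}, Rev. Mat. Iberoam. 32 (2016).

\bibitem{VW} A. Volberg and B. Wick, \emph{Bergman-type singular integral operators and the characterization of Carleson measures for Besov--Sobolev spaces on the complex ball}, Amer. J. Math. 134 (2012).

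\bibitem{Vu1} E. Vuorinen, \emph{$L^p(\mu)\to L^q(\nu)$ characterization for well localized operators}, J. Fourier Anal. Appl. 22 (2016).

\bibitem{Vu2} E. Vuorinen, \emph{Two-weight $L^p$-inequalities for dyadic shifts and the dyadic square function}, Studia Math. 237 (2017).

\end{thebibliography}

\end{document}
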